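\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Cr}{\mathcal{C}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A Jeans criterion for collapse]{A Jeans Criterion for Collapse in the Gravitational Euler-Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A self-gravitating gas is expected to collapse when its mass is well above the Jeans mass. We prove this in spherical symmetry for adiabatic exponents $1<\gamma<\frac65$. If the energy of an entropy solution lies below a scale-invariant negative threshold, its potential energy cannot stay bounded for longer than a fixed multiple of the free-fall time. The shape of the data is arbitrary, and shocks and vacuum are allowed. For $\frac65\le\gamma<\frac43$ we obtain either collapse or a quantitative compression, which is exponential in the energy when $\gamma=\frac65$.
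\end{abstract}

\maketitle

\section{Introduction}

An isentropic gas moving in $\R^3$ under its own gravity obeys the Euler-Poisson system
\begin{equation}
\rho_t+\nabla\cdot(\rho u)=0,\qquad
(\rho u)_t+\nabla\cdot(\rho u\otimes u)+\nabla p=-\rho\nabla\Phi,\qquad
\Delta\Phi=4\pi\rho .
\end{equation}
We take $p=A\rho^\gamma$ with $A>0$ and $1<\gamma<\frac43$, and we study spherically symmetric flows with radial velocity $u(t,r)$. In terms of
\[
n=4\pi r^2\rho,\qquad m=\int_0^r n\,dr',\qquad P=4\pi r^2p,\qquad \Pi=nu^2+P,
\]
the system reads
\begin{equation}\label{EP}
m_t+nu=0,\qquad (nu)_t+\Pi_r=\frac{2P}{r}-\frac{nm}{r^2}.
\end{equation}
The energy is $E=K+U-W$, where
\begin{equation}
K=\frac12\int_0^\infty nu^2dr,\qquad U=\frac1{\gamma-1}\int_0^\infty P\,dr,\qquad
W=\frac12\int_0^\infty\frac{m^2}{r^2}\,dr .
\end{equation}
In a ball of radius $r$, pressure and gravity are of the same order when the enclosed mass is comparable to the Jeans mass
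\begin{equation}
m_J(r)=A^{\frac1{2-\gamma}}r^{\alpha},\qquad \alpha=\frac{4-3\gamma}{2-\gamma}.
\end{equation}
A basic rule of astrophysics, which goes back to Jeans \cite{jeans}, says that a bound cloud much heavier than this must collapse. The purpose of this paper is to derive such a rule from the nonlinear equations.

We first recall what is known. For $\gamma>\frac43$ the energy prevents collapse \cite{dlyy}, and steady stars are stable in a conditional sense \cite{rein}. Jang proved that they are nonlinearly unstable for $\gamma=\frac65$ in \cite{j1} and for $\frac65<\gamma<\frac43$ in \cite{j2}; see also \cite{ccl,linwu}. For $\gamma<\frac65$ no steady star has finite mass.

Collapse itself has been established for particular solutions. These include the homologous solutions of Goldreich and Weber for $\gamma=\frac43$ \cite{gw}, the solutions of Guo, Had\v zi\'c and Jang that follow a collapsing dust cloud \cite{ghj}, the self-similar solutions of Guo, Had\v zi\'c, Jang and Schrecker \cite{ghjs}, and the white dwarfs of Chen and Lin \cite{cl}. For $\gamma=1$ the Larson-Penston collapse is radially stable \cite{ghjs2}. In each case the data lie on or near a special profile. There are also breakdown theorems for large classes of data, such as \cite{mp} and, without pressure, \cite{ct}. They concern classical solutions and do not rule out a weak continuation with finite energy. Such continuations often exist. Without gravity, all radial data of finite mass and energy have a global entropy solution \cite{lw}. With gravity, global solutions of finite energy exist for $\gamma>\frac43$, and for $\frac65<\gamma\le\frac43$ under a bound on the mass \cite{chwy}.

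Our result applies to entropy solutions in the sense of Definition \ref{def}. These are the weak solutions that satisfy the entropy inequalities of Lions, Perthame and Tadmor \cite{lpt} in $r>0$ and gain no energy from the origin. The initial data enter only through their mass $M$ and energy $E_0$.

\begin{thm}\label{main}
Let $1<\gamma<\frac65$. There is a constant $C_0=C_0(\gamma)$ with the following property. Suppose that
\begin{equation}\label{crit}
E_0\le-C_0\,A^{\frac1{4-3\gamma}}M^{\frac{6-5\gamma}{4-3\gamma}},
\qquad\text{and put}\qquad T_*=C_0\,M^{\frac52}|E_0|^{-\frac32}.
\end{equation}
Then there is no entropy solution on $(0,T_*)$ with mass $M$ and energy $E_0$ for which
\[
\esssup_{0<t<T_*}W(t)<\infty .
\]
\end{thm}

Since $W\le C\|\rho\|_{L^{6/5}(\R^3)}^2$, no such solution can reach the time $T_*$ with its density bounded in $L^{6/5}$, let alone in $L^\infty$. To recover the familiar form of the criterion, suppose that the mass initially lies in a ball of radius $R$ and that $K+U\le M^2/4R$. Then $E_0\le-M^2/4R$. Hence \eqref{crit} holds as soon as $M\ge(4C_0)^\alpha m_J(R)$, and $T_*\le8C_0\sqrt{R^3/M}$ is bounded by a multiple of the free-fall time. Also, any nonzero bounded density with compact support, taken at rest, satisfies \eqref{crit} after multiplication by a large constant. To our knowledge this is the first collapse criterion for general data for the inviscid system with pressure.

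Theorem \ref{main} follows from a statement that holds in the whole range $\gamma<\frac43$. It says that a bound cloud can avoid collapse only by storing its binding energy on scales where the mass is not much larger than the Jeans mass.

\begin{thm}\label{gen}
Let $1<\gamma<\frac43$. There is $C_1=C_1(\gamma)$ such that every entropy solution on $(0,T)$ with $E_0<0$, $T\ge C_1M^{5/2}|E_0|^{-3/2}$ and $W\in L^\infty(0,T)$ satisfies
\begin{equation}\label{genest}
|E_0|\le C_1\esssup_{0<t<T}\int_0^\infty\min\{m(t,r),m_J(r)\}^2\,\frac{dr}{r^2}.
\end{equation}
In particular, with $\bar\rho=\|\rho\|_{L^\infty((0,T)\times\R^3)}$ and $C=C(\gamma,A)$,
\begin{equation}\label{dens}
\begin{aligned}
|E_0|&\le C\bigl(1+\log_+(M^5\bar\rho)\bigr)&&\text{if }\gamma=\tfrac65,\\
|E_0|&\le C\bar\rho^{\,(5\gamma-6)/2}&&\text{if }\tfrac65<\gamma<\tfrac43.
\end{aligned}
\end{equation}
\end{thm}

Both theorems are a priori statements. They do not construct solutions or describe the singularity, and their constants come from a compactness argument. For $\gamma\ge\frac65$ we do not prove that collapse occurs. In particular the question in \cite{linwu}, whether collapse occurs arbitrarily close to an unstable Lane-Emden star, is not answered here.

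The difficulty can be seen in the virial identity
\[
\frac12\frac{d^2}{dt^2}\int\rho|x|^2dx=E+K-(4-3\gamma)U .
\]
The kinetic energy has the wrong sign, so Glassey's argument \cite{gl} is not available. Indeed, a collisionless cloud of very negative energy can be held up forever by particles streaming inward and outward through one another. We have to show that a gas cannot imitate this motion by rapid oscillations. The key estimate is Proposition \ref{diss}. Roughly, it says that a ball whose mass $m$ far exceeds $m_J(r)$ dissipates a fixed fraction of $m^2/r$ in shocks within a few free-fall times, unless collapse intervenes. Dissipation makes the energy more negative and so increases $W$.

We prove this estimate by contradiction. A counterexample yields solutions whose pressure and dissipation both tend to zero, and their kinetic densities converge to a collisionless flow. This limit remembers its fluid origin in two ways. If two velocities are present at a point, then so are all the velocities between them. Yet the points where more than one velocity is present carry no mass. We show that these two properties do not allow the mass that falls to the center to come out again. The mass must then accumulate at the center, and our choice of scale excludes this.

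Several tools are borrowed. The kinetic formulation is that of \cite{lpt}, in the radial form of \cite{lw}, and the higher integrability of the density in Lemma \ref{limit} is also taken from \cite{lw}. Lemma \ref{cross} is a form of the div-curl argument \cite{tartar}, written with an interaction functional of Bony's type \cite{bony}. Related functionals give monokinetic limits for granular gases in \cite{jr} and a Liouville theorem for $2\times2$ systems in \cite{amt}. The end of the proof of Lemma \ref{homog} is modeled on the transition layer estimates of \cite{bj}, and Lemma \ref{same} on Kneser's theorem for ordinary differential equations. Scales are selected by a doubling argument as in \cite{pqs}.

The paper is organized as follows. Section 2 defines entropy solutions. Sections 3 and 4 contain the local theory of the limit of vanishing pressure and dissipation. In Section 5 we show that such a limit cannot exist around the center. Section 6 turns this into the dissipation estimate, and the two theorems are proved in Section 7.

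\section{Entropy Solutions and the Kinetic Formulation}

Set $\theta=\frac{\gamma-1}2$ and $\lambda=\frac{3-\gamma}{2(\gamma-1)}$, so that $\lambda>1$ and $2\lambda+1=1/\theta$. For $a\ge0$ and $u,v\in\R$ let
\[
\chi(v)=\chi(a,u;v)=\bigl(a^2-(v-u)^2\bigr)_+^\lambda .
\]
The kinetic density of a flow $(\rho,u)$ is
\begin{equation}\label{f}
f=\Gamma r^2\chi(a,u;v),\qquad a=\theta^{-1}\sqrt{\gamma A}\,\rho^\theta,\qquad
\Gamma=c_\gamma A^{-\frac1{\gamma-1}},
\end{equation}
where $c_\gamma$ is fixed by $\int f\,dv=n$. Then $\int vf\,dv=nu$ and $\theta\int(v-u)^2f\,dv=P=\theta^2na^2/\gamma$. For a function $\psi(v)$ we write
\begin{equation}\label{pairs}
\eta[\psi]=\int\psi f\,dv,\qquad q[\psi]=\int\bigl(\theta v+(1-\theta)u\bigr)\psi f\,dv .
\end{equation}
These are the weak entropy pairs of isentropic gas dynamics, multiplied by $4\pi r^2$.

\begin{defn}\label{def}
Let $M>0$. A pair of measurable functions $\rho\ge0$ and $u$ on $(0,T)\times(0,\infty)$ is an \emph{entropy solution with mass $M$ and energy $E_0$} if the following hold.

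(1) We have $m\le M$ and $\Pi\in L^1_{loc}$, and \eqref{EP} holds in the sense of distributions.

(2) There is a Radon measure $\mu\ge0$ in $(t,r,v)$ such that, for all $\psi\in C_c^\infty(\R)$,
\begin{equation}\label{kin}
\eta[\psi]_t+q[\psi]_r+\frac m{r^2}\eta[\psi']
=\frac{2\theta}r\int(v-u)(\psi-u\psi')f\,dv-\int\psi''\,\mu(\cdot,dv).
\end{equation}

(3) Let $D(I)=\mu(I\times(0,\infty)\times\R)$ for time intervals $I$. For almost every $t$,
\begin{equation}\label{energy}
K(t)+U(t)+D((0,t))\le E_0+W(t).
\end{equation}
\end{defn}

Condition (2) is the kinetic form of the entropy inequalities for convex $\psi$ \cite{lpt,lw}. When the energy flux is integrable one may take $\psi=v^2/2$, which shows that $D(I)$ is the energy dissipated in $r>0$ during $I$. Condition (3) is then the integrated form of the local energy inequality in $\R^3$. Classical solutions satisfy the definition with $\mu=0$, and piecewise smooth solutions with admissible shocks satisfy it as well, provided that no energy enters from infinity.

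Suppose that $W$ is bounded. Then $\rho$ is bounded in $L^\gamma(\R^3)$ and $nu$ is bounded in $L^1(dr)$, uniformly in time. Hence $m$ is continuous, and $m^2/r\le2\|W\|_{L^\infty}$ everywhere.

We will often rescale. Given $t_1\in\R$ and $m_1,r_1>0$, let $\tau_1=(r_1^3/m_1)^{1/2}$ and replace $m$ and $u$ by
\begin{equation}\label{scale}
m_1^{-1}m(t_1+\tau_1t,r_1r),\qquad \tau_1r_1^{-1}u(t_1+\tau_1t,r_1r).
\end{equation}
The result is an entropy solution with $A$ replaced by $(m_J(r_1)/m_1)^{2-\gamma}$. The energies and $D$ are divided by $m_1^2/r_1$, and the ratio $m/m_J$ is unchanged.

\begin{lem}\label{elem}
{\rm(1)} If $\chi(v')>0$ and $0<s<1$, then $\chi(sv+(1-s)v')\ge s^\lambda\chi(v)$.

{\rm(2)} Every $v_0$ is an endpoint of an interval of length $a/2$ on which $\chi\ge2^{-\lambda}\chi(v_0)$.

{\rm(3)} For $\psi\in C_c^\infty(\R)$,
\[
\bigl|q[\psi]-\eta[v\psi]\bigr|+\Bigl|\int(v-u)(\psi-u\psi')f\,dv\Bigr|\le C_\psi\,n\min\{a,1\}.
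\]
\end{lem}

\begin{proof}
The function $\chi^{1/\lambda}$ is concave on its support, which has length $2a$. This gives (1) and (2). In (3) we have $q[\psi]-\eta[v\psi]=(\theta-1)\int(v-u)\psi f\,dv$, and both terms vanish unless $|u|\le a+C_\psi$. The case $a\le1$ is then clear. For $a\ge1$ use $|(v-u)f|\le Cn$ and $|\partial_v((v-u)f)|\le Cn/a$, and integrate by parts in the term containing $\psi'$.
\end{proof}

\section{Crossing of Trajectories in the Cold Limit}

This section and the next are local, and we work in a setting that is stable under blow-up. Let $\Omega\subset\R^2$ be open, with points $y=(t,x)$. Weak convergence of measures is always tested against continuous functions of compact support.

\begin{defn}
A \emph{cold sequence} is a sequence $f_k=\Gamma_k\beta_k(x)\chi(a_k,u_k;v)$ on $\Omega\times\R$. Here $a_k\ge0$ and $u_k$ are measurable functions on $\Omega$, the constants $\Gamma_k$ tend to $\infty$, and $\beta_k$ converges locally uniformly to a positive continuous function $\beta$. With $\eta_k,q_k$ defined by \eqref{pairs}, we require the following.

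(1) $f_k\rightharpoonup f$, where $f(\Omega'\times\R)<\infty$ for every $\Omega'\Subset\Omega$. We call $f$ a \emph{cold limit}.

(2) There are functions $g_k(t,x)$, locally bounded uniformly in $k$, and nonnegative measures $\varepsilon_k\rightharpoonup0$ on $\Omega$ such that, for every $\psi\in C_c^\infty(\R)$, the functions $\eta_k[\psi]$ and $q_k[\psi]$ belong to $L^2_{loc}$ and
\begin{equation}\label{cold}
\bigl|q_k[\psi]-\eta_k[v\psi]\bigr|+\bigl|\eta_k[\psi]_t+q_k[\psi]_x+g_k\eta_k[\psi']\bigr|\le C_\psi\varepsilon_k .
\end{equation}
\end{defn}

After passing to a subsequence we have $g_kf_k\rightharpoonup gf$ for a locally bounded Borel function $g(t,x,v)$, and
\begin{equation}\label{vlasov}
f_t+vf_x-(gf)_v=0 .
\end{equation}

We represent $f$ by curves. Smirnov's theorem \cite[Theorem C]{sm} concerns finite vector measures whose divergence is a finite measure. If such a measure is acyclic, it is an integral of oriented Lipschitz arcs, with no cancellation in the measure or in its divergence. Let $\mathcal U\Subset\Omega\times\R$ be open, and let $\varphi\ge0$ be a cutoff equal to $1$ near $\overline{\mathcal U}$. The measure $\varphi\,(1,v,-g)f$ is acyclic, because its first component is positive. We obtain a finite measure $\nu$ on curves $t\mapsto(t,X(t),\dot X(t))$, which satisfy $\ddot X=-g$ and have no endpoint in $\mathcal U$, such that
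\begin{equation}\label{super}
\int\Theta\,df=\iint\Theta(t,X(t),\dot X(t))\,dt\,\nu(dX)\qquad\text{for }\Theta\in C_c(\mathcal U).
\end{equation}
On the set where $(t,x,v)\in\mathcal U$, $(t,x,v')\in\mathcal U$ and $v\ne v'$ we define the \emph{crossing measure}
\[
\Cr=\iint\sum_{t:\,X(t)=Y(t)}\delta_{(t,X(t),\dot X(t),\dot Y(t))}\,\nu(dX)\,\nu(dY).
\]
It is locally finite, since the accelerations are bounded. We write $f_k'=f_k(t,x,v')$.

\begin{lem}\label{cross}
{\rm(1)} The functions $(v-v')^2f_kf_k'$ are bounded in $L^1_{loc}(\Omega\times\R^2)$.

{\rm(2)} On the set where $\Cr$ is defined, $\theta|v-v'|f_kf_k'\rightharpoonup\Cr$.
\end{lem}

\begin{proof}
For $i=1,2$ let $\Theta_i=\varphi_i(t,x)\psi_i(v)$ be test functions, and put $h_i=\varphi_i\eta_k[\psi_i]$ and $j_i=\varphi_iq_k[\psi_i]$. By \eqref{cold},
\begin{equation}\label{hj}
\partial_th_i+\partial_xj_i=s_i+e_i,\qquad
s_i=\int(\partial_t+v\partial_x-g_k\partial_v)\Theta_i\,f_k\,dv,
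\end{equation}
where the measures $e_i$ tend to zero in total variation. If $\Theta_i\ge0$, it follows that $\int h_i\,dx$ is essentially bounded in $t$, uniformly in $k$. By domination the same holds for $\int(|h_i|+|s_i|)dx$ and any $\Theta_i$. Then \eqref{hj} shows that $h_i(t,\cdot)$ converges weakly, uniformly for $t$ outside a null set.

We differentiate $\iint_{x<x'}h_1(t,x)h_2(t,x')\,dx\,dx'$ in $t$ and integrate over all times. This is justified by mollification, because $h_i,j_i\in L^2$. The terms containing $u_k$ cancel in $j_1h_2-h_1j_2$, and we get
\begin{multline}\label{two}
\theta\int(v-v')\,\Theta_1(t,x,v)\Theta_2(t,x,v')f_kf_k'\\
=\int\!\!\iint_{x<x'}\bigl(s_1(x)h_2(x')+h_1(x)s_2(x')\bigr)dx\,dx'\,dt+o(1).
\end{multline}
The right side is bounded. Taking $\psi_1=v\psi_2$ and symmetrizing in $v,v'$ gives (1).

For (2), suppose that $\Theta_1,\Theta_2$ are supported in $\mathcal U$ and that $\supp\psi_1$ lies strictly to the right of $\supp\psi_2$. By the uniform convergence of $h_i(t,\cdot)$, the integrand on the right of \eqref{two} converges weakly in $(t,x,x')$ to the same expression formed from $f$. It is dominated by $C\tilde h_1(x)\tilde h_2(x')$, where the $\tilde h_i$ come from nonnegative test functions with slightly larger supports, still disjoint in $v$. The limit of this majorant does not charge $\{x=x'\}$, since the times at which two curves meet with different velocities are isolated. So we may pass to the limit on $\{x<x'\}$. By \eqref{super} the limit is
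\[
\iint\int_{\{X<Y\}}\frac d{dt}\bigl[\Theta_1(t,X,\dot X)\Theta_2(t,Y,\dot Y)\bigr]dt\,\nu(dX)\nu(dY)
=\int\Theta_1\Theta_2\,d\Cr .
\]
This proves (2) for $v>v'$. The case $v<v'$ follows by symmetry.
\end{proof}

Let $S=\supp f$, and let $S(y)=\{v:(y,v)\in S\}$ be its fiber over $y\in\Omega$.

\begin{lem}\label{convex}
{\rm(1)} Let $I,I'$ be compact intervals, and let $J$ be a nonempty open interval whose closure lies strictly between them. Let $O$ be an open set whose product with the convex hull of $I\cup I'$ is relatively compact in $\mathcal U$. Then for every Borel set $B\subset O\times I'$,
\[
\Cr\{(t,x,v')\in B,\ v\in I\}\le C(I,I',J)\,\Cr\{(t,x,v')\in B,\ v\in J\}.
\]

{\rm(2)} Every fiber $S(y)$ is an interval.
\end{lem}

\begin{proof}
By Lemma \ref{elem}(1), we have $\chi(v)\chi(v')\le C\chi(v'')\chi(v')$ for $v$ near $I$, $v'$ near $I'$ and $v''\in J$. Integrating against test functions and using Lemma \ref{cross}(2) gives (1).

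For (2), let $v<v'$ belong to $S(y)$. The curves passing near $(y,v)$ have positive measure, and so do those passing near $(y,v')$. Each curve of the first kind crosses each curve of the second kind near $y$. By (1), a set of curves of positive measure meets $O\times J$, for every neighborhood $O$ of $y$ and every open interval $J\Subset(v,v')$. Hence $f(O\times J)>0$, and so $[v,v']\subset S(y)$.
\end{proof}

\section{The Monokinetic Structure of Cold Limits}

The goal of this section is the following property.

\begin{prop}\label{mono}
If $f$ is a cold limit, then $S(y)=\{v\}$ for $f$-almost every $(y,v)$.
\end{prop}

We begin with limits that do not depend on $(t,x)$.

\begin{lem}\label{homog}
Consider a cold sequence in the disc $\{|y|<2\}$ with $\beta=1$ and $g_k\to0$ uniformly. If $f=dt\,dx\,F(dv)$ for a probability measure $F$, then $F$ is a Dirac mass.
\end{lem}

\begin{proof}
Suppose that it is not. Let $B$ be the unit disc. Define measures $\pi_k$ on the half plane of states $\{(a,u):a>0\}$ by
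\[
\int H\,d\pi_k=\frac{\theta\Gamma_k^2}{|B|}\int_{B\cap\{a_k>0\}}H(a_k,u_k)\,dy .
\]
The curves are straight lines, so $\Cr=|v-v'|\,dt\,dx\,F(dv)F(dv')$. By Lemma \ref{cross},
\begin{gather}
\int\chi(v)\chi(v')\,d\pi_k\rightharpoonup F\otimes F\quad\text{on }\{v\ne v'\},\label{off}\\
\sup_k\int\!\!\iint_{I\times I}(v-v')^2\chi(v)\chi(v')\,dv\,dv'\,d\pi_k<\infty
\quad\text{for bounded intervals }I.\label{near}
\end{gather}
We abbreviate $\chi[\psi]=\int\psi\chi\,dv$ and $F[\psi]=\int\psi\,dF$.

\smallskip
\emph{Claim 1.} If $\psi_1,\psi_2\ge0$ are test functions with disjoint supports and $\delta>0$, then
\begin{equation}\label{var}
\int_{a\ge\delta}\bigl(F[\psi_2]\chi[\psi_1]-F[\psi_1]\chi[\psi_2]\bigr)^2d\pi_k\to0 .
\end{equation}

We may take $\delta$ so small that $\chi[\psi_1]\chi[\psi_2]=0$ for $a<\delta$. Then by \eqref{off} the integral of this product over $\{a\ge\delta\}$ tends to $F[\psi_1]F[\psi_2]$. Next write $\chi[\psi_i]^2$ as a double integral in $(v,v')$. The part where $|v-v'|<\delta'$ is at most $C\delta'\max_{\supp\psi_i}\chi^2$. By Lemma \ref{elem}(2) and \eqref{near}, its integral over $\{a\ge\delta\}$ is at most $C_\delta\delta'$. We apply \eqref{off} to the remaining part and let $\delta'\to0$. This gives $\limsup\int_{a\ge\delta}\chi[\psi_i]^2d\pi_k\le F[\psi_i]^2$. Expanding the square proves the claim.

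\smallskip
\emph{Claim 2.} For every test function $\psi\ge0$ there is $R$ such that $\int_{a\ge R}\chi[\psi]^2d\pi_k\to0$.

After enlarging $\psi$ we may assume $F[\psi]>0$. Let $\supp\psi\subset[-R_0,R_0]$. Choose $0\le\psi_2\le1$ with support disjoint from this interval and with $\psi_2=1$ for $R_0+1\le|v|\le R/4$. For $a\ge R$, Lemma \ref{elem}(2) gives $\chi[\psi_2]\ge c(R/4-R_0-1)\chi[\psi]$. Since $F[\psi_2]\le1$, for large $R$ we get $F[\psi]\chi[\psi_2]-F[\psi_2]\chi[\psi]\ge\chi[\psi]$. Now use \eqref{var}.

\smallskip
By \eqref{near}, a subsequence of $\pi_k$ converges weakly on the half plane. By \eqref{var}, every state in the support of the limit satisfies $\chi\otimes F=F\otimes\chi$ off the diagonal. Neither measure charges the diagonal, so $\chi\,dv$ is a multiple of $F$. At most one state $(a_*,u_*)$ has this property. The limit is not zero, by Claim 2 and by \eqref{off} tested with disjointly supported $\psi_1,\psi_2$ such that $F[\psi_i]>0$. Hence $\pi_k$ converges to a positive multiple of the Dirac mass at $(a_*,u_*)$.

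Fix a compact neighborhood of this state in the half plane, and let $G_k\subset B$ be the set where $(a_k,u_k)$ lies in it. The same argument applies to the disc $B'$ of radius $\frac12$. Therefore
\begin{equation}\label{size}
c\,\Gamma_k^{-2}\le|G_k\cap B'|\le|G_k|\le C\Gamma_k^{-2}.
\end{equation}

We now show that the equations do not allow a single state to occupy such a small set. Let $\psi_1\ge0$ be a test function equal to $1$ on $[u_*-a_*,u_*+a_*]$, and let $\psi_2=v\psi_1$. For $i=1,2$ write
\[
Z_k^i=\Gamma_k^{-1}\bigl(\eta_k[\psi_i],q_k[\psi_i]\bigr)=\beta_kZ^i(a_k,u_k),\qquad V^i=Z^i(a_*,u_*).
\]
The determinant of $V^1,V^2$ is $\frac\theta2\iint(v-v')^2\chi(v)\chi(v')>0$, where $\chi=\chi(a_*,u_*;\cdot)$. For small $\delta>0$ we decompose
\[
Z_k^i=V^i\1_{G_k}+b_k^i+d_k^i\quad\text{in }B,\qquad d_k^i=Z_k^i\1_{\{a_k<\delta\}} .
\]
Then, with $\|\cdot\|$ denoting total variation in $B$,
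\begin{equation}\label{errors}
\|\dv Z_k^i\|=o(\Gamma_k^{-1}),\qquad
\|d_k^i\|_{L^4}^4\le C\delta^{4\lambda}\Gamma_k^{-2},\qquad
\|b_k^i\|_{L^1}=o(\Gamma_k^{-2}).
\end{equation}
The first bound follows from \eqref{cold}. In the other two, only states for which $\supp\chi$ meets $\supp\psi_1$ matter. If $a<\delta$, then $|Z^i|^4\le Ca^{8\lambda+4}\le C\delta^{4\lambda}a^{4\lambda+4}$. The inner integral in \eqref{near} equals $ca^{4\lambda+4}$ for a suitable $I$, which gives the second bound. The states with $\delta\le a\le R$ contribute $o(\Gamma_k^{-2})$ to the third, by the convergence of $\pi_k$. Finally let $a\ge R$, and let the test function $\psi\ge0$ equal $1$ within distance $1$ of $\supp\psi_1$. Then $|u|\le Ca$ and $\chi[\psi]\ge ca^\lambda\ge ca$. So $|Z^i|\le Ca\chi[\psi]\le C\chi[\psi]^2$, and Claim 2 applies.

Take $\varphi\in C_c^\infty(B)$ equal to $1$ on $B'$. We have
\[
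V^i\cdot\nabla(\varphi\1_{G_k})=\varphi\dv Z_k^i+\nabla\varphi\cdot(V^i\1_{G_k}+b_k^i+d_k^i)-\dv\bigl(\varphi(b_k^i+d_k^i)\bigr).
\]
Solve these two equations for $\nabla(\varphi\1_{G_k})$ and apply $\Delta^{-1}\dv$. This expresses $\varphi\1_{G_k}$ as a sum of terms of two kinds. Terms of the first kind are Calder\'on-Zygmund operators applied to $\varphi b_k^i$ and $\varphi d_k^i$. These operators are of weak type $(1,1)$ and bounded on $L^4$. Terms of the second kind are convolutions of the remaining expressions with kernels of size $1/|y|$. These map measures to weak $L^2$ and are bounded on $L^4(B)$. By Chebyshev's inequality and \eqref{errors},
\begin{align*}
|G_k\cap B'|&\le C\sum_i\Bigl(\|b_k^i\|_{L^1}+\|d_k^i\|_{L^4}^4+\bigl(\|\dv Z_k^i\|+|G_k|+\|b_k^i\|_{L^1}\bigr)^2\Bigr)\\
&\le\bigl(C\delta^{4\lambda}+o(1)\bigr)\Gamma_k^{-2}.
\end{align*}
Here $C$ does not depend on $\delta$. For small $\delta$ this contradicts \eqref{size}.
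\end{proof}

We will use two elementary facts. First, a Radon measure on $\R^d$ gives mass at least $\delta^{d+1}$ to all sufficiently small balls of radius $\delta$ around almost every one of its points. Second, if a bounded function satisfies $H(\delta)\ge\delta^N$ for small $\delta$, then for each $b>1$,
\begin{equation}\label{doubling}
H(b\delta)\le b^{N+1}H(\delta)\quad\text{along some sequence }\delta\to0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{mono}]
Disintegrate $f=\bar n(dy)F_y(dv)$, where the $F_y$ are probability measures.

\smallskip
\emph{Step 1. For $\bar n$-almost every $y$, the measure $F_y$ is a Dirac mass.}
Almost every $y$ is a Lebesgue point of $F_y[\psi]$ for all test functions $\psi$. By Preiss's theorem \cite[Theorem 2.5]{pr}, for almost every $y$ there are also $\delta_j\to0$ and $c_j>0$ such that $c_j\bar n(y+\delta_j\,\cdot)$ converges to a nonzero Radon measure $n_0$ on $\R^2$. Fix such a point. If $k(j)$ grows fast enough, the functions $c_j\delta_j^2f_{k(j)}(y+\delta_j\,\cdot,v)$ form a cold sequence on every disc. This sequence has $\beta=1$, forces $\delta_jg_{k(j)}\to0$, and limit $n_0\otimes F_y$. By \eqref{vlasov},
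\[
F_y[\psi]\,\partial_tn_0+F_y[v\psi]\,\partial_xn_0=0\quad\text{for all }\psi .
\]
If $F_y$ is not a Dirac mass, this gives $\nabla n_0=0$. After adjusting $c_j$ by a constant factor we contradict Lemma \ref{homog}.

\smallskip
Consequently, for $\bar n$-almost every $y_0=(t_0,x_0)$ there is $u_0$ such that, for every $\ell>0$ and as $\delta\to0$,
\begin{equation}\label{typical}
f\bigl(B_\delta(y_0)\times\{|v-u_0|>\ell/2\}\bigr)=o\bigl(\bar n(B_\delta(y_0))\bigr),\qquad
\bar n(B_\delta(y_0))\ge\delta^3 .
\end{equation}
It remains to show that $S(y_0)$ contains no other velocity. Suppose that it contains $v_0=u_0+10\ell$ with $\ell>0$. The case $v_0<u_0$ is symmetric.

Take a neighborhood $\mathcal U$ of $\{y_0\}\times[u_0-10\ell,u_0+20\ell]$, with its measure $\nu$. We work in a small neighborhood of $y_0$. It is chosen so that the curves passing through it with velocities in $[u_0-5\ell,u_0+15\ell]$ stay in $\mathcal U$, and change their velocity by less than $\ell/10$, during the times considered.

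For $z\in\mathcal U$ let $L(z,\delta)$ be the $\nu$-measure of the curves that meet the ball $B_\delta(z)\subset\R^3$. Call a curve \emph{regular} if each of its points $z\in\mathcal U$ satisfies $L(z,\delta)\ge\delta^5$ for small $\delta$. Almost every curve is regular. Indeed, $\mathcal U$ is covered by $O(2^{3j})$ dyadic cubes of side $2^{-j}$. Consider those cubes that are met by a set of curves of measure less than $2^{-4j}$. Together they are met by a set of curves of measure $O(2^{-j})$, so the Borel-Cantelli lemma applies. In particular, regular curves pass arbitrarily close to $(y_0,v_0)$.

\smallskip
\emph{Step 2. Comparison along a regular curve.}
Let $X$ be a regular curve passing close to $(y_0,v_0)$, so that $|\dot X-v_0|<\ell/2$ on a fixed small interval $I_0$ around $t_0$. For Borel sets $\Sigma\subset I_0$, let $\kappa_1(\Sigma)$ be the measure of the curves that meet $X$ at a time in $\Sigma$ with a velocity within $\ell$ of $u_0$. Define $\kappa_2(\Sigma)$ in the same way, with velocities within $2\ell$ of $u_0+5\ell$. Each such curve meets $X$ only once in $I_0$, so $\kappa_1$ and $\kappa_2$ are measures. We claim that
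\begin{equation}\label{kappa}
\kappa_1\le C\kappa_2,\quad\text{with $C$ independent of $X$.}
\end{equation}

Let $s\in I_0$, $z=(s,X(s),\dot X(s))$ and $\Sigma_\delta=(s-\delta,s+\delta)$, with $\delta$ small. A curve counted in $\kappa_1(\Sigma_\delta)$ and a curve counted in $L(z,\delta)$ are at distance $O(\delta)$ at time $s$, and their velocities differ by at least $8\ell$. So they cross, with $|v-u_0|\le2\ell$ and $(t,x,v')\in B_{b_1\delta}(z)$. Conversely, suppose that two curves cross with $|v-u_0-5\ell|<\ell$ and $(t,x,v')\in B_{b_1\delta}(z)$. Then the first is counted in $\kappa_2(\Sigma_{b\delta})$ and the second in $L(z,b\delta)$. The constants $b>b_1>1$ do not depend on $X$, $s$ or $\delta$. Lemma \ref{convex}(1) now gives
\[
\kappa_1(\Sigma_\delta)L(z,\delta)\le C\kappa_2(\Sigma_{b\delta})L(z,b\delta).
\]
For $\kappa_1$-almost every $s$ the left side is at least $\delta^7$ for small $\delta$. By \eqref{doubling} we get $\kappa_1(\Sigma_{b\delta})\le Cb^8\kappa_2(\Sigma_{b\delta})$ along a sequence $\delta\to0$. The differentiation theorem for measures yields \eqref{kappa}.

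\smallskip
\emph{Step 3. Conclusion.}
For small $\delta$ choose a regular curve $X$ passing within $\delta$ of $(y_0,v_0)$. By \eqref{typical} and \eqref{super}, the curves that meet $B_\delta(y_0)$ with a velocity within $\ell/2$ of $u_0$ have measure at least $\bar n(B_\delta(y_0))/4\delta$. All of them are counted in $\kappa_1(\Sigma)$, where $\Sigma=(t_0-C\delta,t_0+C\delta)$. On the other hand, each curve counted in $\kappa_2(\Sigma)$ spends a time at least $\delta$ in $B_{C'\delta}(y_0)\times\{|v-u_0|>\ell\}$. Thus \eqref{kappa} and \eqref{typical} give
\[
\bar n(B_\delta(y_0))=o\bigl(\bar n(B_{C'\delta}(y_0))\bigr)\quad\text{as }\delta\to0 .
\]
This contradicts \eqref{doubling}.
\end{proof}

\section{Nonexistence of Cold Limits around the Center}

We return to radial flows. From now on we fix
\[
\sigma=\min\{\alpha,\tfrac14\},\qquad\omega(r)=\max\{r^\sigma,r^3\}.
\]

\begin{prop}\label{liouville}
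There is $T_0=T_0(\gamma)$ for which the following is impossible: a sequence of entropy solutions in $\Omega=(-T_0,T_0)\times(0,\infty)$ has continuous $m_k$, has $\Pi_k$ bounded in $L^1_{loc}(\Omega)$, and satisfies
\[
A_k\to0,\qquad D_k((-T_0,T_0))\to0,\qquad m_k\le8\omega(r),\qquad m_k(0,1)=1 .
\]
\end{prop}

Throughout this section we suppose that such a sequence is given. The proposition will follow from three lemmas.

\begin{lem}\label{limit}
A subsequence of the kinetic densities \eqref{f} is a cold sequence with $g_k=m_k/r^2$. Along it, $m_k(t,\cdot)\to m(t,\cdot)$ in $L^1_{loc}$, locally uniformly in $t$. The measure $\int v^2f\,dv$ is locally finite, and
\begin{gather}
m_r=\int f\,dv,\qquad m_t=-\int vf\,dv,\qquad\int gf\,dv=\frac{(m^2)_r}{2r^2},\label{moments}\\
m(t,r-)\le r^2g(t,r,v)\le m(t,r+)\qquad f\text{-almost everywhere}.\label{force}
\end{gather}
\end{lem}

\begin{proof}
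Drop the index $k$ for a moment, and let a superscript $\epsilon$ denote mollification in $(t,r)$. By \eqref{EP},
\[
\bigl(m^\epsilon(nu)^\epsilon\bigr)_t+(m^\epsilon\Pi^\epsilon)_r
=n^\epsilon\Pi^\epsilon-\bigl((nu)^\epsilon\bigr)^2+m^\epsilon\Bigl(\frac{2P}r-\frac{nm}{r^2}\Bigr)^\epsilon .
\]
The Cauchy-Schwarz inequality gives $n^\epsilon\Pi^\epsilon-((nu)^\epsilon)^2\ge n^\epsilon P^\epsilon$. We integrate against a cutoff and use Fatou's lemma. This shows that $n_kP_k=\theta^2n_k^2a_k^2/\gamma$ is bounded in $L^1_{loc}$. In particular each $n_k$ lies in $L^{\gamma+1}_{loc}$, and hence $\eta_k[\psi],q_k[\psi]\in L^2_{loc}$.

Since $n_k=c\Gamma_kr^2a_k^{2\lambda+1}$, for every $\delta>0$ we have
\[
n_k\min\{a_k,1\}\le\delta n_k+\frac{n_k^2a_k^2}{c\,\Gamma_kr^2\delta^{2\lambda+3}} .
\]
As $\Gamma_k\to\infty$, the left side tends to zero in $L^1_{loc}$. Now \eqref{cold} follows from \eqref{kin} and Lemma \ref{elem}(3).

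The bound on $n_ku_k^2$ makes $t\mapsto m_k(t,\cdot)\in L^1_{loc}$ locally H\"older continuous, uniformly in $k$. Together with monotonicity in $r$, this gives the convergence of a subsequence of $m_k$. The bound $\int v^2f_k\,dv\le C\Pi_k$ lets us pass to the limit in the identities \eqref{moments}, which hold for each $k$. Finally, $m_k(t,r_1)f_k\le r^2g_kf_k\le m_k(t,r_2)f_k$ for $r_1<r<r_2$. For almost all $r_1,r_2$ the coefficients converge boundedly for almost every $t$, and $f_k(t)$ has locally bounded mass, uniformly in $t$. So these inequalities pass to the limit, which proves \eqref{force}.
\end{proof}

By a \emph{trajectory} we now mean a positive $C^{1,1}_{loc}$ function $X$ on an interval such that $(t,X,\dot X)\in S$ for all $t$ and
\begin{equation}\label{traj}
m(t,X-)\le-X^2\ddot X\le m(t,X+)\quad\text{for almost every }t .
\end{equation}
Trajectories are concave. They can be joined at a common point of $S$, and a positive $C^1$ limit of trajectories is a trajectory. By \eqref{force}, almost every curve in \eqref{super} is a trajectory while it is in $\mathcal U$. Taking limits of these curves, we see that every point of $S$ is an interior point of a trajectory. Since $m\le8\omega$, a maximal trajectory can end only at $|t|=T_0$ or by reaching the origin.

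\begin{lem}\label{hit}
If $T_0$ is large, depending only on $\gamma$, then some trajectory reaches the origin, forward or backward in time, at a time in $(-T_0,T_0)$.
\end{lem}

\begin{proof}
Otherwise every maximal trajectory is positive and concave on $(-T_0,T_0)$. Hence $|v|\le r/(T_0-1)$ on $S\cap\{|t|\le1\}$, and $|m_t|\le rm_r/(T_0-1)$ there. Since $m(0,r)\ge1$ for $r>1$, we get $m(t,2-)\ge1$ for $|t|\le1$ if $T_0$ is large. Define $\delta$ by $8\delta^\sigma=\frac12$. Let $\varphi\ge0$ be a test function supported in $\{|t|<1,\ r>0\}$ and equal to $1$ on $[-\frac12,\frac12]\times[\delta,2]$. By \eqref{moments} and \eqref{vlasov},
\[
\frac3{32}\le\int\varphi g\,df=\int(v\varphi_t+v^2\varphi_r)\,df\le\frac{C(\sigma)}{T_0-1}.
\]
This is false for large $T_0$.
\end{proof}

We fix such a $T_0$. The properties of $f$ that we have established are invariant under $(t,v)\mapsto(-t,-v)$, and only these will be used. So we may assume that some trajectory reaches the origin forward in time.

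\begin{lem}\label{same}
Let $X,Y$ be maximal trajectories with $X(t_0)=Y(t_0)=r_0$. If $X$ reaches the origin at a time $t_*\in(t_0,T_0)$, then $Y$ reaches it at the same time.
\end{lem}

\begin{proof}
Suppose not. After exchanging $X$ and $Y$ if necessary, $Y$ is positive on $[t_0,t_2]$ for some $t_2\in(t_*,T_0)$. Let $\delta=\frac12\min_{[t_0,t_2]}Y$ and $\mathcal N=(t_*,t_2)\times(0,\delta)$.

\smallskip
\emph{Claim.} For every $(t_1,r_1)\in\mathcal N$ there is $v\in S(t_1,r_1)$ with $r_1-v(t_1-t_0)\ge r_0$.

Let $V=\max\{|\dot X(t_0)|,|\dot Y(t_0)|\}$. Let $S_0$ be the set of points of $S$ such that $t_0\le t\le t_1$ and
\[
\tfrac12r_1\le r\le r_0+V(t-t_0),\qquad-V-C(t-t_0)\le v\le V,\qquad r-v(t-t_0)\ge r_0 .
\]
Here $C$ bounds $8\omega(r)/r^2$ in this range of $r$. The set $S_0$ is compact, and its fibers are intervals by Lemma \ref{convex}(2). By concavity, $r-v(t-t_0)$ does not decrease along trajectories. So a trajectory starting in $S_0$ stays there until $t=t_1$ or $r=r_1/2$, and at that moment we stop it.

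Suppose that the claim fails. Then no stopped trajectory ends at $(t_1,r_1)$. Call it \emph{high} if its final radius exceeds $r_1$, and \emph{low} otherwise. A high trajectory stays above $r_1$, because $v<0$ on $S_0\cap\{r<r_0\}$. Hence, by compactness, the starting points of high trajectories and those of low trajectories form two closed sets that cover $S_0$. Let $H$ be their intersection. Since fibers are connected, a fiber that meets both sets must meet $H$. This applies to the fiber over $(t_0,r_0)$, because $X$ is low and $Y$ is high.

Take a point of $H$ with the largest possible time $t'$, and let $X_+$ and $X_-$ be a high and a low trajectory starting from it. They cannot meet at a later time, since the fiber over the meeting point would intersect $H$. Thus $d=X_+-X_-$ is positive after $t'$, until $X_-$ stops. By \eqref{traj} and the monotonicity of $m$,
\[
\ddot d\le m(t,X_-+)\bigl(X_-^{-2}-X_+^{-2}\bigr)\le Cd .
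\]
As $d(t')=\dot d(t')=0$, this forces $d\le0$. The contradiction proves the claim.

\smallskip
By the claim, every fiber over $\mathcal N$ contains a velocity at most $-v_*$, where $v_*=r_0/(2(t_2-t_0))$. By Proposition \ref{mono}, we have $v\le-v_*$ for $f$-almost every point over $\mathcal N$. So \eqref{moments} gives $m_t\ge v_*m_r$ in $\mathcal N$, which means that $m$ does not decrease along the inward lines $s\mapsto(t+s,r-v_*s)$. But $m\to0$ uniformly as $r\to0$. Hence $m=0$, and therefore $f=0$, over the part of $\mathcal N$ where $r<v_*(t_2-t)$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
For $z\in S$ let $\mathcal T(z)$ be the time at which a trajectory starting from $z$ reaches the origin. We put $\mathcal T(z)=\infty$ if this does not happen before $T_0$. By Lemma \ref{same}, the function $\mathcal T$ is well defined, constant on fibers and constant along trajectories. Its sublevel sets below $T_0$ are closed in $S$. We also note that a trajectory starting with $r\ge1$ and $v\ge0$ stays above $\frac12$ for a time $c_0=c_0(\gamma)>0$, because $\ddot X\ge-CX$ in this range.

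Consider a trajectory that reaches the origin before $T_0$. Near its end we have $\dot X<0$ and $X/|\dot X|\to0$. By concavity, $\mathcal T(t,r,v)\le t+r/|v|$ whenever $v<0$ and the right side is less than $T_0$. So a point near the end of this trajectory has a small neighborhood $\mathcal V$ in $S\cap\{r<1\}$ with the following properties, for some $t_0>-T_0$. We have $t>t_0$ and $\mathcal T<\min\{t_0+c_0,T_0\}$ on $\mathcal V$, and the trajectories through $\mathcal V$ extend backward to time $t_0$.

Since $f(\mathcal V)>0$, there is $z_*\in\mathcal V$ such that the set
\[
\mathcal A=\{z\in S:\mathcal T(z)\le t_*\},\qquad t_*=\mathcal T(z_*),
\]
satisfies $f(\mathcal A\cap\mathcal V)>0$. In fact $f$-almost every $z_*\in\mathcal V$ will do. Let $X_*$ be a trajectory through $z_*$ defined on $(t_0,t_*)$. We record three facts.

(i) The set $\mathcal A$ is invariant along trajectories. By \eqref{super}, the measure $\1_{\mathcal A}f$ therefore solves \eqref{vlasov} in $\Omega$. Integration in $v$ gives the continuity equation for it in $r>0$.

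(ii) The set $\mathcal A$ contains every point of $S$ with $t_0<t<t_*$ and $r<X_*(t)$. Indeed, a trajectory from such a point that survived beyond $t_*$ would meet $X_*$.

(iii) On $\mathcal A\cap\{t>t_0,\ r\ge1\}$ we have $v<0$, because $t_*-t_0<c_0$.

Let $\zeta(r)$ be smooth and nonincreasing, with $\zeta=1$ for $r\le1$ and $\zeta=0$ for $r\ge2$. Put $\zeta_\delta(r)=\zeta(r/\delta)$. For almost every $t$ define
\[
N(t)=\int\zeta\1_{\mathcal A}\,df(t)=\int\zeta_\delta\1_{\mathcal A}\,df(t)+\int(\zeta-\zeta_\delta)\1_{\mathcal A}\,df(t).
\]
On a compact subinterval of $(t_0,t_*)$ and for small $\delta$, the first term equals $-\int\zeta_\delta'm\,dr$ by (ii). We differentiate this term by \eqref{moments} and the second by (i). Using (iii) we find
\[
N'=\int\zeta'v\1_{\mathcal A}\,df(t)\ge0\quad\text{in }(t_0,t_*).
\]
Now fix a small $\delta$. The first term is at most $8(2\delta)^\sigma$. The second is absolutely continuous in $t$ by (i), and it vanishes for $t>t_*$. Hence $N(t)\to0$ as $t\uparrow t_*$. It follows that $N=0$ on $(t_0,t_*)$, which contradicts $f(\mathcal A\cap\mathcal V)>0$.
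\end{proof}

\section{The Dissipation Estimate}

We now turn Proposition \ref{liouville} into a lower bound for the dissipation of a single solution. Let $T_1=12T_0$. It will be important that $T_1$ does not depend on the parameter $\Lambda$ below.

\begin{prop}\label{diss}
For every $\Lambda\ge1$ there is $\varepsilon=\varepsilon(\Lambda,\gamma)\in(0,1)$ with the following property. Let $m_0,r_0>0$, $\tau_0=(r_0^3/m_0)^{1/2}$ and $I=(t_0-T_1\tau_0,t_0+T_1\tau_0)$. Consider an entropy solution with bounded $W$ on an interval containing $I$, such that
\begin{equation}\label{hyp}
m(t_0,r_0)=m_0\ge\frac{m_J(r_0)}\varepsilon,\qquad
\int_I\int_{r_0}^\infty\Pi\,\frac{dr}r\,dt\le\Lambda\,m_0^{3/2}r_0^{-1/2}.
\end{equation}
Then $D(I)\ge\varepsilon\,m_0^2/r_0$.
\end{prop}

\begin{proof}
Suppose that the statement fails for a sequence $\varepsilon\to0$. We rescale each counterexample so as to obtain a sequence forbidden by Proposition \ref{liouville}. By \eqref{scale} we may assume that $t_0=0$ and $m_0=r_0=1$.

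\smallskip
\emph{Step 1. The choice of scale.}
Let $d(t)=1-|t|/T_1$. Since $m\le C\sqrt r$, the supremum of $d(t)^2m(t,r)/\omega(r)$ over $I\times(0,\infty)$ is finite. Choose a point $(t_1,r_1)$ at which this quotient is at least $1$ and at least half of its supremum. Put
\[
m_1=m(t_1,r_1),\qquad d_1=d(t_1),\qquad R=\max\{1,r_1^{-1}\},\qquad b=\tfrac12(3-\sigma).
\]
Then $m_1\ge\omega(r_1)/d_1^2$, and so $\tau_1\le d_1R^{-b}$. Moreover,
\[
m(t,r)\le8m_1\,\omega(r)/\omega(r_1)\quad\text{for }|t-t_1|\le\tfrac12T_1d_1 .
\]

Now rescale by \eqref{scale}. The new solution is defined for $|t|\le6T_0R^b$. On this interval it satisfies
\begin{equation}\label{morrey}
m(0,1)=1,\qquad m\le8\omega(r)\ \text{ for all }r,\qquad m\le64r^\sigma\ \text{ for }r\le2R .
\end{equation}
We have $m_1\ge\omega(r_1)\ge r_1^e$ for each of $e=\alpha,\frac12,\frac13$. So the rescaling increases neither $A$, nor $D$, nor the integral in \eqref{hyp}. On the same interval, therefore,
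\begin{equation}\label{small}
A\le\varepsilon^{2-\gamma},\qquad D\le\varepsilon,\qquad\iint_{r>R}\Pi\,\frac{dr}r\,dt\le\Lambda .
\end{equation}

\smallskip
\emph{Step 2. A local bound on $\Pi$ that is uniform in $R$.}
Let $\zeta$ be the cutoff from Section 5. For $0<\delta<1$ put $h(r)=\max\{1,r\}^b$ and
\[
\xi=\zeta\Bigl(\frac{|t|}{T_0h(r)}\Bigr)\zeta\Bigl(\frac rR\Bigr),\qquad
\varphi=\bigl(1-(\delta/r)^{1/16}\bigr)_+\,\xi^2 .
\]
The function $\varphi$ is Lipschitz. It is supported in the region $\mathcal R=\{\delta\le r\le2R,\ |t|\le2T_0h(r)\}$, where \eqref{morrey} and \eqref{small} are available. Since $h$ is nondecreasing, in $\mathcal R$ we have
\[
\varphi_r\ge c_\delta r^{-17/16}\xi^2-Cr^{-1}\1_{\{r>R\}},\qquad|\varphi_t|\le C\xi/h .
\]
We test the momentum equation with $\varphi$ and drop the term $2P/r$, which has a favorable sign. This gives
\[
\iint\varphi_r\Pi\le\iint\Bigl(\varphi\frac{nm}{r^2}+|\varphi_t|\,n|u|\Bigr).
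\]
By Young's inequality and \eqref{small},
\[
\iint_{\mathcal R}r^{-17/16}\xi^2\,\Pi\le C_\delta\Lambda+C_\delta\iint_{\mathcal R}\Bigl(\frac m{r^2}+\frac{r^{17/16}}{h^2}\Bigr)n .
\]
By \eqref{morrey}, the part $r\le1$ of the last integral is at most $C_\delta$. For $s\ge1$, the part $s\le r\le2s$ is at most
\[
C\bigl(s^{b+2\sigma-2}+s^{17/16+\sigma-b}\bigr)\le Cs^{-1/16},
\]
because $b+2\sigma-2=1+\sigma-b=\frac12(3\sigma-1)\le-\frac18$. The sum over dyadic $s$ is bounded independently of $R$. Together with \eqref{small}, this bounds $\Pi$ in $L^1_{loc}((-T_0,T_0)\times(0,\infty))$, uniformly in $\varepsilon$.

All the conditions listed in Proposition \ref{liouville} now hold as $\varepsilon\to0$, which is impossible.
\end{proof}

\section{Gravitational Collapse}

It remains to sum the dissipation estimate over times and radii.

\begin{proof}[Proof of Theorem \ref{gen}]
Since $E_0<0$, the inequality \eqref{energy} gives, for almost every $t$,
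\begin{equation}\label{neg}
W(t)\ge|E_0|,\qquad\int_0^\infty\Pi\,dr\le2W(t),\qquad D((0,t))\le W(t).
\end{equation}

\emph{Step 1. The choice of a time interval.}
For a closed interval $I$, let $w(I)$ be the average of $W$ over $I$, and let $jI$ be the concentric interval of length $j|I|$. Start with the interval $I$ of length $T/20$ centered at $T/2$. If $w(5I)>2w(I)$, divide $5I$ into ten equal parts and replace $I$ by a part on which the average exceeds $2w(I)$. Repeat this as long as possible.

Each step halves $|I|$ and more than doubles $w(I)$, so it increases $|I|w(I)^{3/2}$. The center moves by at most $T/4$ in total, so $5I$ stays in $(0,T)$. The process stops because $W$ is bounded. The final interval satisfies
\[
w(5I)\le2w(I),\qquad w(I)\ge|E_0|,\qquad|I|\,w(I)^{3/2}\ge\tfrac1{20}C_1M^{5/2}.
\]
The estimate \eqref{genest} is invariant under \eqref{scale}, so we may rescale to $|I|=w(I)=1$. We apply the last inequality of \eqref{neg} on the final fifth of $5I$, and obtain
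\begin{equation}\label{norm}
|E_0|\le1,\qquad M^{5/2}\le\frac{20}{C_1},\qquad\int_{3I}\int_0^\infty\Pi\,dr\,dt\le20,\qquad D(3I)\le10 .
\end{equation}

\emph{Step 2. The estimate at a fixed radius.}
Let $\Lambda\ge1$, and take $\varepsilon$ from Proposition \ref{diss}. We assume that $C_1$ is so large that $M\le1/T_1$. Fix $0<r\le M$ and define
\[
Q(t,r)=\frac{m(t,r)^2}r,\qquad
\mathcal B_r=\{t\in I:\ m(t,r)\ge m_J(r)/\varepsilon,\ \ Q(t,r)\ge r\}.
\]
The set $\mathcal B_r$ is compact. For $t\in\mathcal B_r$ the free-fall time is $\tau(t)=(r^3/m)^{1/2}=r^{5/4}Q^{-1/4}\le r$. So the window $I_t=(t-T_1\tau(t),t+T_1\tau(t))$ lies in $3I$.

Choose $t_1\in\mathcal B_r$ at which $Q$ is largest, and remove all $t$ for which $I_t$ meets $I_{t_1}$. The remaining set is compact, and we repeat the procedure on it. The chosen windows $I_{t_i}$ are disjoint and their lengths do not decrease. Hence $\mathcal B_r$ is exhausted after finitely many steps.

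Write $Q_i,\tau_i$ for the values at $t_i$. A time $t$ removed at step $i$ has $Q(t,r)\le Q_i$, and therefore $|t-t_i|<2T_1\tau(t)$. Since $Q\tau^4=r^5$, this gives
\[
Q(t,r)\le Q_i\min\bigl\{1,(2T_1\tau_i/|t-t_i|)^4\bigr\},\qquad\text{so that}\qquad
\int_{\mathcal B_r}Q\,dt\le C\sum_iQ_i\tau_i .
\]
Note that $Q_i\tau_i=m(t_i,r)^{3/2}r^{1/2}$. For each $i$, either the second condition in \eqref{hyp} fails at $(t_i,r)$, or $D(I_{t_i})\ge\varepsilon Q_i$. In both cases
\[
Q_i\tau_i\le\frac r\Lambda\int_{I_{t_i}}\int_r^\infty\Pi\,\frac{dr'}{r'}\,dt+\frac r\varepsilon D(I_{t_i}).
\]
We sum over $i$ and integrate with respect to $dr/r$. By Fubini's theorem and \eqref{norm},
\begin{equation}\label{sum}
\int_0^M\int_{\mathcal B_r}Q\,dt\,\frac{dr}r\le\frac C\Lambda+\frac{CM}\varepsilon,
\end{equation}
where $C$ depends only on $\gamma$.

\smallskip
\emph{Step 3. Conclusion.}
We have $\int_I\int_0^\infty Q\,\frac{dr}r\,dt=2w(I)=2$. The region $r>M$ contributes at most $M$ to this integral, and so does the region where $r\le M$ and $Q<r$. Outside these two regions and the region in \eqref{sum} we have $m\le\varepsilon^{-1}\min\{m,m_J\}$. Therefore
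\[
2\le\frac C\Lambda+\frac{CM}\varepsilon+2M+\frac1{\varepsilon^2}\int_I\int_0^\infty\min\{m,m_J\}^2\,\frac{dr}{r^2}\,dt .
\]
First choose $\Lambda$ so that $C/\Lambda\le\frac12$. This fixes $\varepsilon$. Then choose $C_1\ge\varepsilon^{-2}$ so large that \eqref{norm} gives $CM/\varepsilon+2M\le\frac12$. The last double integral is then at least $\varepsilon^2\ge|E_0|/C_1$, which proves \eqref{genest}.

To obtain \eqref{dens}, insert $m\le\min\{M,\frac{4\pi}3\bar\rho r^3\}$ in \eqref{genest}. If $\gamma=\frac65$, then $\alpha=\frac12$. The integrand is at most $C/r$, and the regions $r<\bar\rho^{\,-2/5}$ and $r>M^2$ contribute at most $C$. This gives the first bound. If $\gamma>\frac65$, then $\alpha<\frac12$, and splitting the integral at $r=\bar\rho^{\,-(2-\gamma)/2}$ gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\gamma<\frac65$ we have $\alpha>\frac12$. Let $r_J$ be the radius at which $m_J(r_J)=M$. Then
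\[
\int_0^\infty\min\{M,m_J\}^2\,\frac{dr}{r^2}=\frac{2\alpha}{2\alpha-1}\,\frac{M^2}{r_J}
=\frac{2\alpha}{2\alpha-1}\,A^{\frac1{4-3\gamma}}M^{\frac{6-5\gamma}{4-3\gamma}} .
\]
Take any $C_0>\frac{2\alpha}{2\alpha-1}C_1$. An entropy solution on $(0,T_*)$ with bounded $W$ would satisfy the hypotheses of Theorem \ref{gen}, and \eqref{genest} would then contradict \eqref{crit}.
\end{proof}

\end{document}
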